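\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\define}{\textbf}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\BOX}{Box}
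\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{ntheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Orbifold cohomology of toric degenerations and mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the orbifold Hodge groups of the generic fibre of a Gross--Siebert toric degeneration in terms of the underlying affine manifold with singularities. We deduce that the mirror pairs of Gross and Siebert have mirror stringy Hodge numbers in every dimension. The duality respects the action of a finite group up to the orientation character, and it exchanges the Lefschetz operator with the graded monodromy operator. For non-trivial gluing data, it holds after a twist by explicit local systems of finite order.
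\end{abstract}

\maketitle

\section{Introduction}

The first test of a proposed mirror pair of $n$-dimensional Calabi--Yau varieties $X$ and $\check X$ is the identity $h^{p,q}(X)=h^{n-p,q}(\check X)$. From dimension four onwards, the known constructions give singular varieties which need not have crepant resolutions, and the identity has to be stated for the stringy Hodge numbers of Batyrev and Dais \cite{BD}. In this form it was proved by Batyrev and Borisov for complete intersections in toric varieties \cite{BB}. Stapledon computed the representation of a finite group on the cohomology of an invariant toric hypersurface, and conjectured that the duality lifts to the representation ring, up to a determinant character \cite[Conjecture~9.1]{Sta1}. He proved this in \cite{Sta2}. All of these results rely on an ambient toric variety. Our aim is to prove the duality, with its equivariant refinement, for the mirror pairs of Gross and Siebert, where there is no such ambient space.

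The construction of Gross and Siebert \cite{GS1,GS2,GS3} is an algebraic form of the Strominger--Yau--Zaslow conjecture, and it includes Batyrev--Borisov duality \cite{Gro1}. Its input is a closed, oriented, integral affine manifold $B$ with \emph{simple} singularities, together with a decomposition $\sP$ into lattice polytopes and a convex, multivalued, piecewise linear function $\varphi$. One glues the toric varieties of the cells of $\sP$, and deforms their union to a family $\cX$ over $\C[[t]]$. The generic fibre $X$ is a Calabi--Yau variety with abelian quotient singularities. The mirror $\check X$ is obtained in the same way from the discrete Legendre transform $\check B$. We call a degeneration \define{standard} if its gluing data are trivial (see Section~\ref{s:setup}).

Let $\Lambda$ be the local system of integral tangent vectors on the smooth part of $B$, and let $\iota$ be the inclusion of that part into $B$. When $X$ and $\check X$ are both smooth, which is automatic for $n\le 3$, Gross and Siebert proved that $h^{p,q}(X)=\dim H^q(B,\iota_*\ext^p\Lambda_\C)$, and deduced the duality \cite{GS2}. In the singular case this formula fails for ordinary as well as for stringy Hodge numbers, and the relation between the three sets of numbers was left open (see \cite{Gro2}). Ruddat \cite{Rud} studied the ordinary Hodge groups of degenerations of hypersurface type by means of Jacobian rings, and proved a duality in dimensions two and four. We prove the duality in all dimensions. Our results hold for simple singularities, and more generally whenever $B$ has \emph{simplicial monodromy} (Definition~\ref{d:simplicial}).

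\begin{ntheorem}[Theorem~\ref{t:mirror}]
Let $X$ and $\check X$ be the generic fibres of standard degenerations of types $B$ and $\check B$. Then
\[
h^{p,q}_{\st}(X)=h^{n-p,q}_{\st}(\check X)\quad\text{for all } p,q.
\]
If a finite group $G$ of symmetries of $B$ acts on both degenerations, and $\ori\colon G\to\{\pm1\}$ is the orientation character, then
\[
H^{p,q}_{\orb}(X)=\ori\cdot H^{n-p,q}_{\orb}(\check X)\in R(G).
\]
\end{ntheorem}

Here $H^{p,q}_{\orb}$ denotes the orbifold Hodge groups of Chen and Ruan \cite{CR}, whose dimensions are the stringy Hodge numbers \cite{Yas}. The second statement is the analogue of Stapledon's conjecture for toric degenerations. It does not contain all of \cite{Sta2}, since an invariant polytope need not have an invariant lattice triangulation.

The theorem follows from a formula for the orbifold Hodge groups. The monodromy of $\Lambda$ near a point of $B$ is described by two families of lattice simplices, which are exchanged by the Legendre transform. Each family has a finite set of box points. In Section~\ref{s:sectors} we assemble the pairs $(\beta,\gamma)$ of box points into a finite poset $\sS$, and define sheaves $\cA^r$ on $\sS$ whose stalks are explicit subquotients of $\ext^r\Lambda_\C$. A connected component $S$ of $\sS$ carries three integers: the heights $k_S$ and $\check k_S$ of $\beta$ and $\gamma$, and the number $c_S$ of branches of the singular locus on which both are non-zero.

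\begin{ntheorem}[Theorem~\ref{t:formula}]
For a standard degeneration,
\[
h^{p,q}_{\st}(X)=\sum_{S\in\pi_0(\sS)}\dim H^{\,q-k_S-\check k_S+c_S}\big(S,\cA^{\,p+k_S-\check k_S}\big).
\]
\end{ntheorem}

The component with $\beta=\gamma=0$ contributes $H^q(B,\iota_*\ext^p\Lambda_\C)$. The components with $\gamma=0$ add up to the ordinary Hodge number $h^{p,q}(X)$, and the others give the twisted sectors. For the Dwork pencil of quintics, the box points account for $100$ of the $101$ dimensions of $H^{2,1}$, and give the induced representations found in \cite{Sta1} (Example~\ref{e:quintic}).

For arbitrary gluing data, the Hodge numbers are not determined by $B$ (Example~\ref{e:twist}). The special fibre of $\cX$ defines a rank one local system $\ell$ of finite order on the twisted sectors of $\check X$, and the special fibre of $\check\cX$ likewise defines $\check\ell$ on the twisted sectors of $X$. These play the role of discrete torsion (cf.\ \cite{Rua}). Let $\bH^{p,q}(\cX,\check\ell)$ be the fibre at $t=0$ of the orbifold Hodge bundle with coefficients in $\check\ell$.

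\begin{ntheorem}[Theorem~\ref{t:general}, Theorem~\ref{t:operators}]
For any degenerations of types $B$ and $\check B$, there are natural isomorphisms
\[
\bH^{p,q}(\cX,\check\ell)\cong\bH^{n-p,q}(\check\cX,\ell).
\]
Up to signs, they exchange the Lefschetz operator of the polarization with the graded residue of the Gauss--Manin connection.
\end{ntheorem}

The proof has three steps. We first degenerate all twisted sectors together with $X$, and resolve their sheaves of logarithmic forms by sheaves on toric strata. For the untwisted sector this resolution is due to Gross and Siebert \cite[\S3]{GS2}, and the passage to the special fibre uses a theorem of Felten, Filip and Ruddat \cite{FFR}. Next we compute the cohomology on each stratum. This is a functorial version of the computation for Fermat hypersurfaces in \cite[\S8]{Sta1} and \cite{Rud}, and it follows Griffiths' idea of generating cohomology by Kodaira--Spencer classes. Finally, we use groups which act only on individual strata to split the resulting spectral sequence into pieces with a single row. The appearance of two sets of box points is modelled on the formula of Borisov and Mavlyutov for toric hypersurfaces \cite{BM}.

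The paper is organized as follows. Section~\ref{s:setup} describes the degenerations we consider, and Section~\ref{s:sectors} contains the combinatorial constructions. In Section~\ref{s:twisted} we extend the twisted sectors over $\C[[t]]$. The three steps above are carried out in Section~\ref{s:hodge}. We deduce mirror symmetry in Section~\ref{s:mirror}, and give examples in Section~\ref{s:examples}.

\medskip
\noindent
{\it Notation and conventions.}
We put $R=\C[[t]]$ and $K=\C((t))$, while $R(G)$ is the complex representation ring of $G$. A representation over $K$ is identified with the complex representation having the same character. We write $\ext V$ for the full exterior algebra of $V$, $\ext^{>0}V$ for its part of positive degree, and $\det V$ for its top degree.

\section{The setup}\label{s:setup}

In this section, we fix the combinatorial data and list the properties of toric degenerations which the proof uses.

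Let $(B,\sP,\varphi)$ be a positive, polarized, integral tropical manifold \cite[\S1]{GS3}, with $B$ closed, connected and oriented of dimension $n\ge2$. In particular, $\sP$ is a decomposition of $B$ into embedded lattice polytopes. The letters $v,\omega,\rho,\sigma$ always denote cells of dimensions $0,1,n-1,n$, and we call $\rho$ a \define{wall}. A cell $\tau$ has a tangent lattice $M_\tau$ and a normal lattice $Q_\tau$, with identifications $Q_\tau=M_\sigma/M_\tau$ for $\sigma\supseteq\tau$. The cells containing $\tau$ form a complete fan in $Q_\tau$. On this fan, $\varphi$ is the support function $m\mapsto-\min\langle\check\tau,m\rangle$ of a lattice polytope $\check\tau$ in $N_\tau=\Hom(Q_\tau,\Z)$. The faces of $\check\tau$ are the $\check\tau'$ with $\tau'\supseteq\tau$. These polytopes are the cells of the \define{discrete Legendre transform} $\check B$.

The identifications $Q_v=M_\sigma$ define the local system $\Lambda$. For $\omega\subseteq\rho$, consider the loop through the two vertices of $\omega$ and the two maximal cells containing $\rho$. Its monodromy is
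\begin{equation}\label{e:monodromy}
m\longmapsto m+\kappa_{\omega\rho}\langle\check d_\rho,m\rangle d_\omega,\qquad \kappa_{\omega\rho}\ge0,
\end{equation}
where $d_\omega$ and $\check d_\rho$ are suitably oriented generators of $M_\omega$ and $N_\rho$. The Legendre transform has local system $\Lambda^*$ and the same numbers $\kappa_{\omega\rho}$.

An \define{interval} is a pair $e=[\tau,\tau']$ of cells with $\tau\subseteq\tau'$. We order intervals by inclusion, so that $e$ increases when $\tau$ shrinks and $\tau'$ grows. We abbreviate $[\tau,\tau]$ to $\tau$. Form the bipartite graph on the edges $\omega\subseteq\tau$ and the walls $\rho\supseteq\tau'$ in which $\omega$ and $\rho$ are joined when $\kappa_{\omega\rho}\ne0$. Let $I(e)$ be the set of its connected components other than isolated points.

\begin{definition}\label{d:simplicial}
We say that $B$ has \define{simplicial monodromy} if we are given positive integers $a_\omega$ and $\check a_\rho$ such that the following hold for every cell $\tau$.
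\begin{enumerate}
\item If $\omega$ and $\rho$ lie in the same $i\in I(\tau)$, then $\kappa_{\omega\rho}=a_\omega\check a_\rho$.
\item For $i\in I(\tau)$ there is a lattice simplex $\Delta_{\tau,i}$ in $M_\tau$ whose normal fan is refined by that of $\tau$. Its face corresponding to an edge $\omega$ has length $a_\omega$ if $\omega\in i$, and is a point otherwise. There is a lattice simplex $\check\Delta_{\tau,i}$ in $N_\tau$ related in the same way to $\check\tau$ and the $\check a_\rho$.
\item The tangent spaces of the $\Delta_{\tau,i}$, $i\in I(\tau)$, are linearly independent, and so are those of the $\check\Delta_{\tau,i}$.
\end{enumerate}
\end{definition}

We assume this from now on. The condition is invariant under the Legendre transform. If $B$ is simple in the sense of \cite[Definition~1.60]{GS1}, then it holds with $a_\omega=\check a_\rho=1$.

By (1), the components of our graphs are complete bipartite. Hence $e\le e'$ gives an injection $I(e')\subseteq I(e)$. For $e=[\tau,\tau']$ and $i\in I(e)$, put $\Delta_{e,i}=\Delta_{\tau,i}$ and $\check\Delta_{e,i}=\check\Delta_{\tau',i}$. These simplices have positive dimension and are defined up to translation. If $e\le e'$ and $i\in I(e')$, then $\Delta_{e',i}$ and $\check\Delta_{e',i}$ are faces of $\Delta_{e,i}$ and $\check\Delta_{e,i}$.

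We next recall the local models of \cite[\S2]{GS2}. Let $J\subseteq I(\tau)$. Enlarge $J$ to a set $J^+$ with $\dim\tau$ elements, putting $\check\Delta_{\tau,i}=\{0\}$ for the new indices. In $N_\tau\oplus\Z\oplus\Z^{J^+}$, consider the \define{vertical} vectors $(\check\sigma,1,0)$ for $\sigma\supseteq\tau$, and the \define{horizontal} vectors $(w,0,\epsilon_i)$, where $w$ is a vertex of $\check\Delta_{\tau,i}$ and $\epsilon_i$ is a standard basis vector. The horizontal vectors are linearly independent. Let $U_{\tau,J}$ be the affine toric variety of the cone spanned by all of these vectors. The projections to $\Z$ and $\Z^{J^+}$ define monomials $t$ and $t_i$ on $U_{\tau,J}$.

\begin{definition}\label{d:degeneration}
A \define{degeneration of type $B$} is a flat, projective, polarized $R$-scheme $\cX$ with the following properties.
\begin{enumerate}[(D1)]
\item The special fibre $X_0$ is the union of the polarized toric varieties $X_\tau$ of the cells $\tau$, glued by torus-equivariant maps according to $\sP$. We write $O_\tau$ for the open orbit of $X_\tau$.
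\item For $i\in I(\tau)$ we are given a divisor $Z_{\tau,i}\subseteq X_\tau$ with equation $f_{\tau,i}=\sum c_uz^u$, where $u$ runs over the vertices of $\Delta_{\tau,i}$ and all $c_u\ne0$. For $i\in I([\tau,\tau'])$ we have $Z_{\tau',i}\cap X_\tau=Z_{\tau,i}$.
\item Let $x\in O_\tau$ be a closed point and $J=\{i\mid x\in Z_{\tau,i}\}$. Then $x\in\cX$ and the origin of $U_{\tau,J}\times_{\mathbb A^1}\Spec R$ have a common \'etale neighbourhood over $R$, called a \define{chart}. On it, $X_\sigma$ is the divisor of the ray $(\check\sigma,1,0)$, and $Z_{\tau',i}$ is the divisor of $t_i$ in $X_{\tau'}$ for $i\in J\cap I([\tau,\tau'])$.
\item Let $\rho$ be a wall between $\sigma_+$ and $\sigma_-$, with $\check d_\rho$ positive on $\sigma_+$. Let $v\in\rho$, and let $m\in Q_v$ satisfy $\langle\check d_\rho,m\rangle=1$. \'Etale locally at the generic point of $X_\rho$, there is a relation
\[
x_+x_-=g\,t^{b},
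\]
where $b$ is the length of $\check\rho$. Here $x_\pm$ vanishes on $X_{\sigma_\mp}$ and, up to non-zero constants, $x_\pm|_{X_{\sigma_\pm}}=z^{\pm m}$ and $g|_{X_\rho}=f_{\rho,v}^{\check a_\rho}$. The function $f_{\rho,v}$ is $f_{\rho,i}$ divided by its term corresponding to $v$ if $I(\rho)=\{i\}$, and is $1$ if $I(\rho)$ is empty.
\end{enumerate}
The degeneration is \define{standard} if the $X_\tau$ are glued by the usual inclusions and all $c_u=1$. We write $X$ for the generic fibre.
\end{definition}

\begin{remark}\label{r:GS}
For simple $B$, these are the degenerations studied by Gross and Siebert, with $B$ as intersection complex. Properties (D1), (D2) and (D4) describe a positive toric log Calabi--Yau space and its log structure \cite[\S\S3--5]{GS1}. The standard case is that of trivial gluing data with the normalized log structure. Property (D3) says that the deformation is divisorial \cite[Theorem~2.6, Definition~2.7]{GS2}; one passes from all finite orders to $R$ by Artin approximation. The deformations constructed in \cite{GS3} are divisorial \cite[\S2]{GS2}, and they are projective when the gluing data are projective, for instance trivial \cite[Appendix~A]{GHS}. So standard degenerations of types $B$ and $\check B$ exist for every simple $B$. In what follows we use only Definition~\ref{d:degeneration}.
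\end{remark}

\section{Sheaves on the poset of sectors}\label{s:sectors}

In this section, we define the combinatorial side of our formula and check that it is symmetric under the Legendre transform.

A \define{sheaf} $\mathcal F$ on a finite poset is a covariant functor to vector spaces. Its cohomology, the derived limit, is computed by the complex with terms
\begin{equation}\label{e:cochains}
\bigoplus_{s_0<\dots<s_j}\mathcal F(s_j).
\end{equation}
Let $\Int(\sQ)$ denote the poset of intervals of a finite poset $\sQ$. Its order complex is a subdivision of the order complex of $\sQ$.

\begin{lemma}\label{l:intervals}
Suppose that $\sQ$ has a least element $\tau_0$, and let $\mathcal F$ be a sheaf on $\sQ$. Then the sheaf $[\tau,\tau']\mapsto\mathcal F(\tau')$ on $\Int(\sQ)$ has cohomology $\mathcal F(\tau_0)$, in degree $0$.
\end{lemma}
\begin{proof}
An injective sheaf on $\sQ$ is a sum of constant sheaves supported on sets $\sQ_{\le\tau}$. The pullback of such a summand is the constant sheaf on the intervals contained in $[\tau_0,\tau]$. This is injective and has the same global sections. So pullback preserves cohomology. On $\sQ$, taking global sections is evaluation at $\tau_0$, which is exact.
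\end{proof}

Let $e=[\tau,\tau']$. Define $\BOX(e)$ to be the set of families $\beta=(\beta_{i,u})$ of numbers in $[0,1)$, indexed by $i\in I(e)$ and the vertices $u$ of $\Delta_{e,i}$, such that
\[
k_i:=\sum_u\beta_{i,u}\in\Z\ \text{ for all } i,\qquad\sum_{i,u}\beta_{i,u}u\in M_\tau.
\]
Put $|\beta|=\sum k_i$ and $I(\beta)=\{i\mid k_i>0\}$. For $i\in I(\beta)$, at least two of the $\beta_{i,u}$ are non-zero. Let $L_e\subseteq M_\tau$ be generated by the edge vectors of the $\Delta_{e,i}$. If $u_i$ is any vertex of $\Delta_{e,i}$, then $\beta\mapsto\sum\beta_{i,u}(u-u_i)$ identifies $\BOX(e)$ with the torsion subgroup of $M_\tau/L_e$. For $e\le e'$, extension by zero gives an injection $\BOX(e')\subseteq\BOX(e)$, which agrees with the natural map of torsion subgroups. We define $\BOX^\vee(e)$ in the same way from the $\check\Delta_{e,i}$ and $N_{\tau'}$.

\begin{definition}
The \define{poset of sectors} $\sS$ consists of the triples $s=(e,\beta,\gamma)$ with $\beta\in\BOX(e)$ and $\gamma\in\BOX^\vee(e)$. We put $(e,\beta,\gamma)\le(e',\beta',\gamma')$ if $e\le e'$ and $\beta,\gamma$ are the extensions by zero of $\beta',\gamma'$. The poset of pairs $(e,\gamma)$, ordered in the same way, is denoted $\sT$.
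\end{definition}

The numbers
\[
k=|\beta|,\qquad\check k=|\gamma|,\qquad c=\#\big(I(\beta)\cap I(\gamma)\big)
\]
are constant on each connected component $S$ of $\sS$. We denote them by $k_S,\check k_S,c_S$.

Fix $s=(e,\beta,\gamma)$ and a maximal cell $\sigma\supseteq\tau'$. For $i\in I(e)$, let $V_i\subseteq M_{\sigma,\C}$ and $\check V_i\subseteq M_{\sigma,\C}^*$ be the complexified tangent spaces of $\Delta_{e,i}$ and $\check\Delta_{e,i}$. Inside $\ext M_{\sigma,\C}$, let $A_i$ be the subspace killed by wedge product with $V_i$, and $\check A_i$ the subspace killed by contraction with $\check V_i$. Put
\[
\cN_s=\bigcap_{i\in I(e)}(A_i+\check A_i)\ \cap\bigcap_{i\in I(\beta)}A_i\ \cap\bigcap_{i\in I(\gamma)}\check A_i,
\]
\[
\cA_s=\Big(\cN_s\Big/\sum_{i}\cN_s\cap A_i\cap\check A_i\Big)\otimes\det\C^{I(\beta)\cap I(\gamma)},
\]
where the last sum is over those $i$ which lie in exactly one of $I(\beta)$ and $I(\gamma)$. We grade $\cA_s=\bigoplus_r\cA^r_s$ by the degree in $\ext M_{\sigma,\C}$.

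Two choices of $\sigma$ are compared by passing through a vertex of $\tau$. The ambiguity is generated by the maps \eqref{e:monodromy} with $\omega\subseteq\tau$ and $\rho\supseteq\tau'$. For $\omega,\rho\in i$, such a map acts by $\alpha\mapsto\alpha+\kappa_{\omega\rho}\,d_\omega\wedge(\check d_\rho\lrcorner\,\alpha)$, and so fixes $A_i+\check A_i$ pointwise. Hence $\cN_s$ and $\cA_s$ do not depend on $\sigma$. As $s$ increases, $I(e)$ and the spaces $V_i,\check V_i$ decrease. So the identity map of $\ext M_{\sigma,\C}$ makes $\cN$ and $\cA$ into sheaves on $\sS$.

Every $\check V_j$ annihilates every $V_i$. We can therefore choose a splitting
\begin{equation}\label{e:split}
M_{\sigma,\C}=E\oplus\bigoplus_{i\in I(e)}(V_i\oplus U_i)
\end{equation}
in which $\check V_i$ is dual to $U_i$ and annihilates the other summands. Apart from the determinant line, $\cA_s=\ext E\otimes\bigotimes_i\cA_{s,i}$, where
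\begin{equation}\label{e:table}
\cA_{s,i}=\begin{cases}
\ext V_i\oplus(\det V_i\otimes\ext^{>0}U_i)&\text{if } i\notin I(\beta),\ i\notin I(\gamma),\\
\det V_i\otimes(\ext U_i/\ext^0U_i)&\text{if } i\in I(\beta),\ i\notin I(\gamma),\\
\ext V_i/\det V_i&\text{if } i\notin I(\beta),\ i\in I(\gamma),\\
\det V_i&\text{if } i\in I(\beta),\ i\in I(\gamma).
\end{cases}
\end{equation}

\begin{remark}\label{r:affine}
The component $\beta=\gamma=0$ of $\sS$ is $\Int(\sP)$. It indexes the pieces of the common refinement of $\sP$ and its dual decomposition. On this component, $\cA^r_s$ is the space of local monodromy invariants in $\ext^r\Lambda_\C$, so its cohomology is $H^*(B,\iota_*\ext^r\Lambda_\C)$.
\end{remark}

\begin{proposition}\label{p:star}
The map $([\tau,\tau'],\beta,\gamma)\mapsto([\check\tau',\check\tau],\gamma,\beta)$ identifies the posets of sectors of $B$ and $\check B$. It exchanges $k$ and $\check k$ and preserves $c$. The orientation of $B$ gives isomorphisms $\cA^r_B\cong\cA^{n-r}_{\check B}$, which change sign when the orientation is reversed.
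\end{proposition}
\begin{proof}
The first two statements follow from the definitions. The orientation gives a generator of $\det\Lambda^*$. Contraction into this generator is an isomorphism $\ext^r\Lambda\to\ext^{n-r}\Lambda^*$ which, up to sign, exchanges wedge products with contractions. It therefore takes the spaces $A_i$ and $\check A_i$ of $B$ to the spaces $\check A_i$ and $A_i$ of $\check B$. The definition of $\cA_s$ is symmetric under this exchange.
\end{proof}

\section{Twisted sectors}\label{s:twisted}

In this section, we extend the twisted sectors of $X$ over $R$, and reduce the computation of their Hodge groups to the special fibre. Let $\cX$ be a degeneration of type $B$.

The locus $t\ne0$ in $U_{\tau,J}$ is the toric variety of the simplicial Gorenstein cone spanned by the horizontal vectors. Since $\cX$ is proper, the charts cover it, and so $X$ has Gorenstein abelian quotient singularities. Let $Y\to X$ be the coarse space of the inertia stack of the canonical smooth stack over $X$, and let $\cY$ be the normalization of $\cX$ in $Y$.

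Consider a chart at $x\in O_\tau$, with set of horizontal vectors $H$. The twisted sectors of a toric orbifold are orbit closures indexed by box points \cite{BCS}, and orbit closures are normal. So, over the chart, $\cY$ is a disjoint union of branches indexed by the $\gamma\in\BOX^\vee(\tau)$ with $I(\gamma)\subseteq J$. The branch of $\gamma$ is the orbit closure of the cone spanned by the support $\theta\subseteq H$ of $\gamma$. Its age is $|\gamma|$. We call $\gamma$ the \define{label} of the corresponding point of $\cY$ over $x$.

\begin{lemma}\label{l:label}
Labels do not depend on the chart.
\end{lemma}
\begin{proof}
Let $\cO$ be the strict henselization of $\cX$ at $x$, and let $\Pi$ be the fundamental group of the regular locus of $\Spec\cO[1/t]$. By the logarithmic Abhyankar lemma (see \cite{Ill}), the complement of the toric boundary in $\Spec\cO$ has as fundamental group the profinite completion of $N_\tau\oplus\Z\oplus\Z^{J^+}$. Restoring the horizontal divisors shows that $\Pi$ is the completion of
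\[
(N_\tau\oplus\Z\oplus\Z^{J^+})/\Z H=(N_\tau/\check L)\oplus\Z,
\]
where $\check L$ is generated by the edge vectors of the $\check\Delta_{\tau,i}$ with $i\in J$. The isotropy groups of the canonical stack embed in $\Pi$, and the image of the isotropy element with label $\gamma$ is the torsion element $\gamma$.

It remains to see that the map $N_\tau\oplus\Z\to\Pi$ is intrinsic. It is induced by the analogous fundamental group at the generic point of $O_\tau$. There $N_\tau\oplus\Z$ is dual to the group of Cartier divisors supported on $X_0$, and the vertical vector $(\check\sigma,1)$ is the order along $X_\sigma$. These vectors span $N_\tau\oplus\Z$ rationally, so the identification is the same for all charts.
\end{proof}

A chart at $x$ induces charts at nearby points by passing to faces of its cone. Thus labels specialize by extension by zero. Let $(e,\gamma)\in\sT$ with $e=[\tau,\tau']$, and put
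\[
Z_{e,\gamma}=\bigcap_{i\in I(\gamma)}Z_{\tau,i}\subseteq X_\tau.
\]
If $x\in Z_{e,\gamma}\cap O_{\tau_0}$, then $\gamma$ lies in $\BOX^\vee([\tau_0,\tau'])\subseteq\BOX^\vee(\tau_0)$, and so labels a point over $x$. These points form a closed subvariety $Y_{e,\gamma}$ of the special fibre $Y_0$, which maps isomorphically to $Z_{e,\gamma}$. In a chart it is the intersection of $X_\tau$ with a branch. It decreases as $(e,\gamma)$ increases.

Let $y\in Y_0$ lie over $x\in O_{\tau_0}$, and let its label have support $\theta$. For $\tau\supseteq\tau_0$, let $H_\tau\subseteq H$ consist of the vectors $(w,0,\epsilon_i)$ with $w$ in the face of $\check\Delta_{\tau_0,i}$ corresponding to $\check\tau$. Then $H_\tau=\bigcup_{\sigma\supseteq\tau}H_\sigma$. Put
\[
\sP_y=\{\tau\supseteq\tau_0\mid\theta\subseteq H_\tau\}.
\]
For $\tau'\in\sP_y$, the label of $y$ lies in $\BOX^\vee([\tau_0,\tau'])$, because each index which occurs in $\theta$ occurs at least twice. It follows that
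\begin{equation}\label{e:local}
\{(e,\gamma)\in\sT\mid y\in Y_{e,\gamma}\}\cong\Int(\sP_y).
\end{equation}

A \define{twist} is a rank one local system $\lambda$ on $\sT$ with finite monodromy. The posets \eqref{e:local} are contractible, so the constant sheaves $\lambda(e,\gamma)$ on the $Y_{e,\gamma}$ glue to a local system on $Y_0$. It is trivialized by a finite cyclic \'etale cover, which extends uniquely to $\cY$. We obtain a torsion line bundle $\cL$ on $\cY$.

\begin{example}\label{e:ell}
For $\beta\in\BOX(e)$, consider the line
\[
\ell(e,\beta)=\C\cdot z^{\sum\beta_{i,u}u}\prod_if_{\tau,i}^{-k_i}
\]
of rational functions on $X_\tau$. Restriction of functions makes $\ell$ a local system on the poset of pairs $(e,\beta)$. For sufficiently divisible $N$, its $N$th power is trivialized by $\prod(c_uz^u/f_{\tau,i})^{N\beta_{i,u}}$. Hence $\ell$ is a twist for $\check B$. If $\cX$ is standard, then the displayed generator trivializes $\ell$, compatibly with all symmetries of $B$.
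\end{example}

Let $W^p_\cY$ be the sheaf of reflexive relative $p$-forms on $\cY/R$ with logarithmic poles along $Y_0$. Put $W^p_{Y_0}=W^p_\cY/tW^p_\cY$, and define $W^p_\cX$ and $W^p_{X_0}$ similarly. We omit $p$ to denote the sum over all degrees.

We recall their description in a chart (cf.\ \cite[\S4]{Dan}, \cite[\S7]{FFR}). Let $P$ be the monoid of $U_{\tau_0,J}$, and let $\overline M$ be the complexified quotient of $P^{\mathrm{gp}}$ by the exponent of $t$. The elements of $H$ are linear forms on $\overline M$. For $m\in P$ and $H'\subseteq H$, put
\[
F_m(H')=\ext\Big(\bigcap_{h\in H',\ h(m)=0}\ker h\Big)\subseteq\ext\overline M.
\]
Checking regularity along each toric divisor gives
\begin{equation}\label{e:weights}
W_\cX=\bigoplus_{m\in P}z^mF_m(H),\qquad W_\cY=\bigoplus_{m\in P\cap\theta^\perp}z^mF_m(H),
\end{equation}
the second on the branch with support $\theta$. Here we use the linear independence of $H$, which ensures that the horizontal divisors of the branch correspond to $H\smallsetminus\theta$. Reducing modulo $t$ keeps exactly those $m$ for which $z^m$ is not divisible by $t$. The projection from the first sum to the second is intrinsic, since on the generic fibre it is the restriction of forms to a twisted sector.

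Let $\cY^a$ be the part of $\cY$ of age $a$. Define
\begin{align*}
H^{p,q}_{\orb}(X,\lambda)&=\bigoplus_aH^{q-a}(\cY^a,W^{p-a}_\cY\otimes\cL)\otimes_RK,\\
\bH^{p,q}(\cX,\lambda)&=\bigoplus_aH^{q-a}(Y_0^a,W^{p-a}_{Y_0}\otimes\cL).
\end{align*}
For trivial $\lambda$, the first space is the usual orbifold Hodge group $H^{p,q}_{\orb}(X)$.

\begin{proposition}\label{p:basechange}
The spaces $H^{p,q}_{\orb}(X,\lambda)$ and $\bH^{p,q}(\cX,\lambda)$ are the generic and special fibres of a free $R$-module of finite rank. In particular, they have the same dimension. For trivial $\lambda$, they have the same character for any finite group acting on $\cX$ over $R$.
\end{proposition}
\begin{proof}
Felten, Filip and Ruddat prove the following for a proper log toroidal family over $\C[t]/(t^{j+1})$, with the log structure $1\mapsto t$ on the base. The sheaves $W^p$ commute with base change, and their cohomology groups are free and commute with base change \cite[Theorem~1.10 and \S8]{FFR}. The local models they allow include any affine toric variety with a monomial $t$ whose divisor is reduced, with the log structure of that divisor. Each branch of $\cY$ has this form, since $t$ has order one on every vertical vector. The same holds for the \'etale cover which trivializes $\cL$. Apply the theorem to this cover for all $j$, pass to the limit by the theorem on formal functions, and take an eigenspace of the covering group. The trace of an automorphism of finite order of a free $R$-module is constant, which gives the last statement.
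\end{proof}

\section{Hodge groups of the special fibre}\label{s:hodge}

In this section, we prove the following formula. We regard $\ell$ and $\lambda$ as local systems on $\sS$ by pullback.

\begin{theorem}\label{t:formula}
For a degeneration $\cX$ of type $B$ and a twist $\lambda$, there is a natural isomorphism
\[
\bH^{p,q}(\cX,\lambda)\cong\bigoplus_{S\in\pi_0(\sS)}H^{\,q-k_S-\check k_S+c_S}\big(S,\ \cA^{\,p+k_S-\check k_S}\otimes\ell\otimes\lambda\big).
\]
\end{theorem}

The version in the introduction follows from this, Example~\ref{e:ell} and Proposition~\ref{p:basechange}.

\subsection{Step 1}
We resolve $W_{Y_0}$ by sheaves on the $Y_{e,\gamma}$. The sheaf $W^1_{X_0}$ is locally free at the generic point of $X_\tau$. Let $\Omega_\tau$ be its fibre there, a vector space over $\C(X_\tau)$. For $\sigma\supseteq\tau$, the forms $\dlog z^m$ on $X_\sigma$ give a map $\delta_\sigma\colon M_\sigma\to\Omega_\tau$ which takes a basis to a basis. We call it the \define{frame} of $\sigma$.

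Let $e=[\tau,\tau']$ and $v\in\tau$. For $i\in I(e)$, write $Z_i=Z_{\tau,i}$, and let $f_{i,v}$ be $f_{\tau,i}$ divided by its term corresponding to $v$. Let $w_{i,\sigma}$ be the vertex of $\check\Delta_{e,i}$ corresponding to $\sigma\supseteq\tau'$. The logarithmic derivative of the relation in (D4) gives
\[
\delta_{\sigma_+}(m)-\delta_{\sigma_-}(m)=\check a_\rho\langle\check d_\rho,m\rangle\dlog f_{\rho,v}\qquad(m\in Q_v).
\]
If $\rho\supseteq\tau'$, then $f_{\rho,v}$ restricts on $X_\tau$ to $f_{i,v}$ when $\rho\in i\in I(e)$, and to $1$ otherwise. Crossing a sequence of such walls, we obtain, for $\sigma,\sigma'\supseteq\tau'$,
\begin{equation}\label{e:transition}
\delta_{\sigma'}(m)=\delta_\sigma(m)+\sum_{i\in I(e)}\langle w_{i,\sigma}-w_{i,\sigma'},m\rangle\dlog f_{i,v}.
\end{equation}
Observe that $\dlog f_{i,v}\in\C(X_\tau)\otimes V_i$.

Let $\cE_e\subseteq\Omega_\tau$ be the $\cO_{X_\tau}$-module generated by $\delta_\sigma(M_\sigma)$ and the logarithmic differentials of local equations of the $Z_i$, $i\in I(e)$. By \eqref{e:transition}, neither $\cE_e$ nor the contraction of forms with $\check V_i$ depends on $\sigma\supseteq\tau'$. Define sheaves on $X_\tau$ by
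\[
W_e=\bigcap_{\sigma\supseteq\tau'}\cO_{X_\tau}\cdot\ext\delta_\sigma(M_\sigma),\qquad W_e^{(i)}=W_e\cap(\ext\cE_e)(-Z_i),
\]
\[
W_{e,\gamma}=W_e\Big/\sum_{i\in I(\gamma)}W_e^{(i)}.
\]
The last is a sheaf on $Z_{e,\gamma}$, which we identify with $Y_{e,\gamma}$.

\begin{proposition}\label{p:resolution}
Restriction of forms makes $(e,\gamma)\mapsto W_{e,\gamma}$ a functor from $\sT$ to sheaves on $Y_0$, and gives an exact sequence
\[
0\to W_{Y_0}\to\bigoplus_{s_0\in\sT}W_{s_0}\to\bigoplus_{s_0<s_1}W_{s_1}\to\bigoplus_{s_0<s_1<s_2}W_{s_2}\to\cdots.
\]
\end{proposition}
\begin{proof}
All maps are induced by restricting forms on $X_0$ to generic points of strata, and $W_{Y_0}$ is locally a quotient of $W_{X_0}$. So we may check in a chart both that the maps are defined and that the sequence is exact. Let $y$, $\tau_0$ and $\theta$ be as in \eqref{e:local}. For $\tau\supseteq\tau_0$, let $P_\tau\subseteq P$ be the face corresponding to $X_\tau$. It is the product of the monoid of the cone of $\tau$ in $Q_{\tau_0}$ with the free monoid on the $t_i$. If $m\in P_\tau$ and $h\in H_\tau$ has index $i$, then $h(m)$ is the exponent of $t_i$ in $z^m$.

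On $X_\sigma$, the frame generates the forms with logarithmic poles along the $X_\rho$ and no poles along the divisors $t_i=0$. Its exterior algebra is therefore $\bigoplus_{m\in P_\sigma}z^mF_m(H_\sigma)$. Restricting to $X_\tau$ and intersecting over $\sigma\supseteq\tau'$ gives
\[
W_e=\bigoplus_{m\in P_\tau}z^mF_m(H_{\tau'}).
\]
At the generic point of $Z_i$ we have $\cE_e=\cO\otimes\overline M$. So $W_e^{(i)}$ is the sum of the terms in which $t_i$ has positive exponent. Hence, for $e\in\Int(\sP_y)$,
\[
W_{e,\gamma}=\bigoplus_{m\in P_\tau\cap\theta^\perp}z^mF_m(H_{\tau'}).
\]
Comparing with \eqref{e:weights}, we see that all maps are defined, and that in each degree $m$ they are inclusions or zero.

Fix $m\in P\cap\theta^\perp$ with $z^m$ not divisible by $t$, and let $\tau_m$ be the smallest cell with $m\in P_{\tau_m}$. An element of $H$ which vanishes on $m$ lies in $H_{\tau_m}$. Hence $\tau_m\in\sP_y$ and $F_m(H)=F_m(H_{\tau_m})$. Put $\sQ=\{\tau\in\sP_y\mid\tau\supseteq\tau_m\}$. In degree $m$, the complex following $W_{Y_0}$ is the complex \eqref{e:cochains} of the sheaf $[\tau,\tau']\mapsto F_m(H_{\tau'})$ on $\Int(\sQ)$. By Lemma~\ref{l:intervals}, it is a resolution of $F_m(H)$.
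\end{proof}

\subsection{Step 2}
We compute the cohomology of $W_{e,\gamma}$. The subgroup
\[
\Gamma_e=\Hom(M_\tau/L_e,\C^*)
\]
of the torus of $X_\tau$ fixes each $f_{i,v}$. Let it act on $\Omega_\tau$ by fixing a frame $\delta_\sigma$ with $\sigma\supseteq\tau'$. By \eqref{e:transition}, this action is independent of $\sigma$ and preserves the sheaves above. For $e\le e'$, restriction is equivariant for the natural homomorphism $\Gamma_e\to\Gamma_{e'}$. The characters of $\Gamma_e$ of finite order are the elements of $\BOX(e)$.

\begin{proposition}\label{p:stratum}
Only characters of finite order occur in $H^*(X_\tau,W^p_{e,\gamma})$. For $s=(e,\beta,\gamma)\in\sS$, the $\beta$-eigenspace is concentrated in degree $k-c$. There are natural isomorphisms
\[
H^{k-c}(X_\tau,W^p_{e,\gamma})_\beta\cong\cA^{p+k}_s\otimes\ell(e,\beta)
\]
which commute with restriction for $s\le s'$.
\end{proposition}

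We first treat projective space. Let $Z\subseteq\P^d$ be the hyperplane $y_0+\dots+y_d=0$, where $d\ge1$. Let $V$ be the space of invariant one-forms on the torus of $\P^d$, and let $\cV$ be the sheaf of one-forms with logarithmic poles along $Z$ and the coordinate hyperplanes. Put
\[
\cK=(\ext\cV)(-Z)\subseteq\cO\otimes\ext V.
\]
Let $\eta\in H^1(\cV^\vee(-Z))$ be the image of $1$ under the connecting map of
\[
0\to\cV^\vee(-Z)\to V^*\otimes\cO(-Z)\to\cO_Z\to0.
\]

\begin{lemma}\label{l:bott}
For $0\le k\le d$, the cohomology of $\cK(-kZ)$ is one-dimensional. It lies in cohomological degree $k$ and form degree $d-k$, and it equals $\eta^k\lrcorner\det V$.
\end{lemma}
\begin{proof}
A section of $\cV^\vee$ lifts uniquely to a vector field $\sum\xi_jy_j\partial/\partial y_j$ with $\sum\xi_jy_j=0$. By the Euler sequence, $\cV^\vee\cong\Omega^1(1)$. Since $\det\cV(-Z)=\cO\otimes\det V$, contraction identifies the part of $\cK(-kZ)$ of form degree $d-j$ with $\Omega^j(j-k)\otimes\det V$. As $j-d\le j-k\le j$, Bott's formula shows that this has no cohomology unless $j=k$. In that case the only cohomology is $H^k(\Omega^k)=\C$. The class $\eta\in H^1(\Omega^1)$ is non-zero because $\cO(-1)$ has no cohomology. So $\eta^k\ne0$.
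\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:stratum}]
Fix $\sigma\supseteq\tau'$ and a splitting \eqref{e:split}, and work in the frame $\delta_\sigma$. The terms of the $f_{\tau,i}$ define a $\Gamma_e$-invariant morphism
\[
\pi=(\pi_i)\colon X_\tau\longrightarrow\prod_{i\in I(e)}\P^{d_i},\qquad d_i=\dim\Delta_{e,i},
\]
and $Z_i$ is the pullback of the hyperplane $Z\subseteq\P^{d_i}$. The $Z_i$ are reduced and meet transversally in each torus orbit, since the $V_i$ are independent. With the notation of Lemma~\ref{l:bott} on the $i$th factor, $\cE_e=(\cO\otimes E)\oplus\bigoplus_i(\pi_i^*\cV_i\oplus\cO\otimes U_i)$. We claim that
\begin{equation}\label{e:product}
W_e=\ext E\otimes\bigotimes_i\pi_i^*W_i,\qquad W_i=(\cO\otimes\ext V_i)\oplus(\cK_i\otimes\ext^{>0}U_i).
\end{equation}
Both sides are reflexive, so it is enough to compare them at the generic point of a prime divisor. If the divisor lies in no $Z_i$, then all frames generate the same module. Along $Z_i$, let $\res\colon\cE_e\to\cO_{Z_i}$ be the residue in the frame $\delta_\sigma$. By \eqref{e:transition}, the frame $\delta_{\sigma'}$ generates the kernel of $\res+(w_{i,\sigma'}-w_{i,\sigma})$. So $W_e$ consists of the sections of $\ext\cE_e$ whose restriction to $Z_i$ is killed by contraction with $\res$ and with $\check V_i$. This proves \eqref{e:product}.

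Let $W_e^{[i]}\subseteq W_e$ be the subsheaf killed by contraction with $\check V_i$. Then $W_e^{(i)}$, $W_e^{[i]}$ and their intersection are obtained from \eqref{e:product} by replacing $W_i$ with $\cK_i\otimes\ext U_i$, $\cO\otimes\ext V_i$ and $\cK_i$ respectively. For $D\subseteq I(\gamma)$, put
\[
\cR_D=\bigcap_{i\in D}W_e^{(i)}\cap\bigcap_{i\in I(\gamma)}W_e^{[i]}.
\]
The sheaves $\cR_D\otimes\det\C^D$, placed in degree $-\#D$, form a complex $\cR$ under the signed inclusion maps. It is defined without choices and is compatible with restriction. It is obtained from \eqref{e:product} by replacing $W_i$ with $[\cK_i\to\cO\otimes\ext V_i]$ for each $i\in I(\gamma)$. Locally, the pullback of this map is diagonal, each entry being a unit or an equation of $Z_i$. These equations form a regular sequence, so $\cR$ is a resolution of $W_{e,\gamma}$.

The morphism $\pi$ factors through the toric variety of the Minkowski sum of the $\Delta_{e,i}$. The derived direct image of $\cO_{X_\tau}$ on that variety is its structure sheaf. Its multigraded coordinate ring is free over that of $\prod\P^{d_i}$, with a basis of monomials indexed by $\BOX(e)$. Hence
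\begin{equation}\label{e:push}
R\pi_*\cO_{X_\tau}=\bigoplus_{\beta\in\BOX(e)}\ell(e,\beta)\otimes\big(\boxtimes_i\,\cO(-k_iZ)\big),
\end{equation}
and this is the decomposition into eigensheaves of $\Gamma_e$. The first assertion follows from the projection formula.

By the K\"unneth formula, the $\beta$-eigenspace is the tensor product of $\ell(e,\beta)\otimes\ext E$ with one factor for each $i$. We have $0\le k_i\le d_i$, and $\cO(-k_iZ)$ has no cohomology if $k_i>0$. Lemma~\ref{l:bott} gives the following factors.
\begin{itemize}
\item If $i\notin I(\gamma)$ and $k_i=0$, we get $\ext V_i\oplus(\det V_i\otimes\ext^{>0}U_i)$ in degree $0$.
\item If $i\notin I(\gamma)$ and $k_i>0$, we get $(\eta^{k_i}\lrcorner\det V_i)\otimes\ext^{>0}U_i$ in degree $k_i$.
\item If $i\in I(\gamma)$ and $k_i=0$, we get $\ext V_i/\det V_i$ in degree $0$.
\item If $i\in I(\gamma)$ and $k_i>0$, we get $\eta^{k_i}\lrcorner\det V_i$ in degree $k_i-1$.
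\end{itemize}
This is the list \eqref{e:table}, with form degrees lowered by $k_i$. The total cohomological degree is $k-c$.

It remains to describe the isomorphism without choices. Consider the exact sequence
\[
0\to\cE_e^\vee\to M_\sigma^*\otimes\cO_{X_\tau}\to\bigoplus_{j\in I(e)}\cO_{Z_j}(Z_j)\to0,
\]
where the last map differentiates the equations of the $Z_j$. Twist it by $-Z_i$, and let $\eta_i\in H^1(\cE_e^\vee(-Z_i))$ be the image of $1\in H^0(\cO_{Z_i})$. Under the splitting, $\eta_i=\pi_i^*\eta$.

We claim that $\eta_i$ is independent of $\sigma$. The sheaf $\cE_e^\vee$ surjects canonically onto the sheaf $\Theta$ of vector fields on $X_\tau$ tangent to the toric boundary and to the $Z_j$, with kernel $N_\tau\otimes\cO$. The image of $\eta_i$ in $H^1(\Theta(-Z_i))$ is defined by the analogous sequence with $M_\tau$ in place of $M_\sigma$, so it does not involve $\sigma$. Moreover, $\eta_i$ is $\Gamma_e$-invariant, and $H^1(\cO(-Z_i))^{\Gamma_e}=0$ by \eqref{e:push}. This proves the claim. For $e\le e'$ we may use the same $\sigma$ for both intervals, and it follows that $\eta_i$ restricts to $\eta_i$ for $i\in I(e')$.

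Since $\dlog f_{i,v}\in\C(X_\tau)\otimes V_i$, crossing a wall does not change $\delta_\sigma(\alpha)$ for $\alpha\in\cN_s$. Put $D_0=I(\beta)\cap I(\gamma)$. We obtain a natural map $\delta\colon\cN_s\to H^0(\cR_{D_0})$. Contraction with $\cE_e^\vee$ preserves $\cR_{D_0}$, and the operators $\eta_i\lrcorner$ commute with each other. So there is a natural map
\begin{equation}\label{e:map}
\cN_s\otimes\ell(e,\beta)\longrightarrow H^k(\cR_{D_0})_\beta,\qquad\alpha\otimes g\longmapsto g\cdot\Big(\prod_i\eta_i^{k_i}\Big)\lrcorner\,\delta(\alpha).
\end{equation}
By the computation above, $H^*(\cR_D)_\beta$ vanishes unless $D\supseteq D_0$, and is then concentrated in degree $k$. Hence $H^{k-c}(W_{e,\gamma})_\beta$ is naturally a quotient of $H^k(\cR_{D_0})_\beta\otimes\det\C^{D_0}$. Compose this quotient map with \eqref{e:map}, tensored with $\det\C^{D_0}$. Factor by factor, the composite induces the isomorphism with $\cA_s\otimes\ell(e,\beta)$ found above. Every map involved commutes with restriction.
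\end{proof}

\subsection{Step 3}
We now separate the characters and finish the proof.

\begin{proof}[Proof of Theorem~\ref{t:formula}]
Let $C(e,\gamma)$ be the \v Cech complex of $W^p_{e,\gamma}\otimes\lambda(e,\gamma)$ for the cover of $X_\tau$ by its maximal invariant affine open sets. This is a complex of sheaves on $\sT$. By Proposition~\ref{p:resolution}, its hypercohomology is $H^*(Y_0,W^p_{Y_0}\otimes\cL)$.

Each $C(e,\gamma)$ is the direct sum of its $\Gamma_e$-eigenspaces. Restriction sends the eigenspace of a character $\chi$ into the sum of the eigenspaces of those characters of $\Gamma_{e'}$ which pull back to $\chi$. If $\chi$ has infinite order, then so do all of these. Thus the eigenspaces of characters of infinite order form a subcomplex of sheaves of $C$. By Proposition~\ref{p:stratum} it is acyclic, and we may replace $C$ by the quotient
\[
\overline C(e,\gamma)=\bigoplus_{\beta\in\BOX(e)}C(e,\gamma)_\beta.
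\]
Recall that $\BOX(e')\to\BOX(e)$ is injective. So, in $\overline C$, restriction maps the summand of $\beta$ to the summand of $\beta$ if $\beta\in\BOX(e')$, and to zero otherwise.

A chain in $\sS$ is the same as a chain in $\sT$ together with a box point $\beta$ for its largest element. Therefore the double complex \eqref{e:cochains} of $\overline C$ on $\sT$ equals that of the complex $(e,\beta,\gamma)\mapsto C(e,\gamma)_\beta$ on $\sS$. It is a direct sum over the components $S$ of $\sS$. By Proposition~\ref{p:stratum}, the complex on $S$ has the single cohomology sheaf $\cA^{p+k_S}\otimes\ell\otimes\lambda$, in degree $k_S-c_S$. Since $Y_{e,\gamma}$ has age $|\gamma|$, we conclude that
\[
H^q(Y_0^a,W^p_{Y_0}\otimes\cL)\cong\bigoplus_{S:\ \check k_S=a}H^{q-k_S+c_S}(S,\cA^{p+k_S}\otimes\ell\otimes\lambda).
\]
Replace $(p,q)$ by $(p-a,q-a)$ and sum over $a$.
\end{proof}

\section{Equivariant mirror symmetry}\label{s:mirror}

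In this section, we compare the formulas for $B$ and $\check B$. Let $\cX$ and $\check\cX$ be degenerations of these types, and let $\ell$ and $\check\ell$ be their local systems from Example~\ref{e:ell}.

\begin{theorem}\label{t:general}
The orientation of $B$ determines natural isomorphisms
\[
\bH^{p,q}(\cX,\check\ell)\cong\bH^{n-p,q}(\check\cX,\ell).
\]
In particular, $\dim H^{p,q}_{\orb}(X,\check\ell)=\dim H^{n-p,q}_{\orb}(\check X,\ell)$.
\end{theorem}
\begin{proof}
Fix a component $S$ of $\sS$, and put $j=q-k_S-\check k_S+c_S$ and $r=p+k_S-\check k_S$. By Theorem~\ref{t:formula}, $S$ contributes $H^j(S,\cA_B^r\otimes\ell\otimes\check\ell)$ to the left side. On the right side, $k_S$ and $\check k_S$ are exchanged, and $(n-p)+\check k_S-k_S=n-r$. So $S$ contributes $H^j(S,\cA_{\check B}^{n-r}\otimes\check\ell\otimes\ell)$. These groups are isomorphic by Proposition~\ref{p:star}. The last statement follows from Proposition~\ref{p:basechange}.
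\end{proof}

A \define{symmetry} of $B$ is an automorphism of $(B,\sP,\varphi)$ which preserves the numbers $a_\omega$ and $\check a_\rho$. It may reverse the orientation. A symmetry acts on the special fibre of a standard degeneration by toric isomorphisms between the strata.

\begin{theorem}\label{t:mirror}
If $\cX$ and $\check\cX$ are standard, then $h^{p,q}_{\st}(X)=h^{n-p,q}_{\st}(\check X)$ for all $p,q$. Suppose further that $G$ is a finite group of symmetries of $B$ whose actions on the special fibres extend to actions on $\cX$ and $\check\cX$ over $R$. Then
\[
H^{p,q}_{\orb}(X)=\ori\cdot H^{n-p,q}_{\orb}(\check X)\in R(G).
\]
\end{theorem}
\begin{proof}
By Example~\ref{e:ell}, $\ell$ and $\check\ell$ have $G$-invariant trivializations. The isomorphism of Theorem~\ref{t:formula} involves no choices, so it is equivariant. The isomorphism of Proposition~\ref{p:star} is equivariant up to $\ori$. Now apply Theorem~\ref{t:general} and Proposition~\ref{p:basechange}.
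\end{proof}

\begin{remark}
The equality of stringy Hodge numbers needs only that $\ell$ and $\check\ell$ be trivial. Their monodromy lies in a finite group which depends only on $B$. So the equality also holds whenever the gluing maps and the coefficients $c_u$ on both sides can be deformed continuously to the standard ones.
\end{remark}

We turn to the two operators. Let $\widetilde W^p$ be the reduction modulo $t$ of the sheaf of absolute reflexive logarithmic forms on $\cY$, where we impose $da=a'(t)\,dt$ for $a\in R$. Let $\widehat W^p$ be the reduction modulo $t$ of the sheaf of invariant relative reflexive logarithmic forms on the $\C^*$-bundle over $\cY$ given by the polarization. By the analogue of \eqref{e:weights}, there are exact sequences
\[
0\to W^{p-1}_{Y_0}\xrightarrow{\dlog t\,\wedge}\widetilde W^p\to W^p_{Y_0}\to0,\qquad0\to W^{p+1}_{Y_0}\to\widehat W^{p+1}\to W^p_{Y_0}\to0.
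\]
After tensoring with $\cL$, their connecting maps give operators
\[
\mathsf N\colon\bH^{p,q}\to\bH^{p-1,q+1},\qquad\mathsf L\colon\bH^{p,q}\to\bH^{p+1,q+1}.
\]
The first is the graded residue of the Gauss--Manin connection, and the second is cup product with the first Chern class of the polarization. For the component $\beta=\gamma=0$, the next result goes back to Gross and Siebert \cite[\S5]{GS2}.

\begin{theorem}\label{t:operators}
The operators $\mathsf N$ and $\mathsf L$ respect the decomposition of Theorem~\ref{t:formula}. On each summand, the isomorphism of Theorem~\ref{t:general} takes $\mathsf N$ to $\pm\mathsf L$ and $\mathsf L$ to $\pm\mathsf N$.
\end{theorem}
\begin{proof}
We define two local systems of rank $n+1$. Let $\widehat\Lambda$ have as stalk on $\sigma$ the lattice of the cone over $\sigma$, in which a vertex $v$ gives a vector $[v]$. Its stalk at $v$ is $Q_v\oplus\Z$, and the identification is $(m,a)\mapsto m+a[v]$. Let $\widetilde\Lambda$ have stalks $M_\sigma\oplus\Z$ and $Q_v\oplus\Z$, with the identification $(m,a)\mapsto(m,a+\langle\check\sigma,m\rangle)$ from the second to the first, where $\check\sigma$ is regarded as a vertex of $\check v$. There are exact sequences
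\[
0\to\Z\to\widetilde\Lambda\to\Lambda\to0,\qquad0\to\Lambda\to\widehat\Lambda\to\Z\to0.
\]
By construction, the dual of the first sequence for $B$ is the second sequence for $\check B$. The monodromy of $\widehat\Lambda$ is still given by \eqref{e:monodromy}, with $\check d_\rho$ extended so as to vanish on the cone over $\rho$. By duality, the same holds for $\widetilde\Lambda$, with $d_\omega\in M_\sigma\oplus0$. So the construction of Section~\ref{s:sectors} gives sheaves $\widetilde\cA$ and $\widehat\cA$ on $\sS$. In \eqref{e:split}, the only change is that $E$ gains a line. Hence there are exact sequences
\begin{equation}\label{e:extensions}
0\to\cA^{r-1}\to\widetilde\cA^r\to\cA^r\to0,\qquad0\to\cA^{r+1}\to\widehat\cA^{r+1}\to\cA^r\to0.
\end{equation}

The argument of Section~\ref{s:hodge} used the description \eqref{e:weights} in charts, the frames, and the transition formula \eqref{e:transition}. All three hold for $\widetilde W$ and $\widehat W$, as we now check. In \eqref{e:weights}, $\overline M$ gains one dimension, on which $H$ vanishes. For $\widetilde W$, the frame on $X_\sigma$ sends $(m,a)$ to $\dlog z^m+a\dlog t$. The extra term $b\dlog t$ in the derivative of (D4) is absorbed by the identifications defining $\widetilde\Lambda$, because $\check\sigma_--\check\sigma_+=b\,\check d_\rho$. For $\widehat W$, the frame sends $[v]$ to the logarithmic differential of the monomial section of the polarization corresponding to $v$. These sections, normalized at the point $X_v$, agree on the intersections of the $X_\sigma$ which contain $X_v$. So \eqref{e:transition} holds in both cases.

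Steps 1--3 therefore apply to $\widetilde W$ and $\widehat W$, compatibly with the sequences which define $\mathsf N$ and $\mathsf L$. On a component $S$, each sequence gives a short exact sequence of complexes, all having their only cohomology sheaf in degree $k_S-c_S$. By \eqref{e:map}, the sequences of cohomology sheaves are \eqref{e:extensions} tensored with $\ell\otimes\check\ell$, up to signs. Thus $\mathsf N$ and $\mathsf L$ are, up to signs, the corresponding connecting maps. Finally, the proof of Proposition~\ref{p:star} in rank $n+1$ identifies the first sequence of \eqref{e:extensions} for $B$ and $r$ with the second for $\check B$ and $n-r$, and vice versa.
\end{proof}

\section{Examples}\label{s:examples}

In this section, we work out the formula for the quintic, and show that the twists in Theorem~\ref{t:general} are needed.

\begin{example}[The Dwork pencil]\label{e:quintic}
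Let $\cX=\{x_0\cdots x_4=t\sum x_j^5\}\subseteq\P^4_R$, with its action of $G=\Sym_5$. This is a standard degeneration in which $B$ is the boundary of the standard $4$-simplex, $a_\omega=5$, $\check a_\rho=1$ and $\ori=\sgn$. The set $I([\tau,\tau'])$ has one element if $1\le\dim\tau\le\dim\tau'\le2$, and is empty otherwise. We have $\Delta_\tau=5\tau$, and all $\check\Delta_\tau$ are unimodular. So $\gamma=0$, and there are two kinds of component with $\beta\ne0$.

If the support of $\beta$ is a triangle $\rho$, then the component is a point and $\cA=\det\Lambda_\C$. There are $60$ such components with $k=1$ and $60$ with $k=2$. Each contributes a line to $H^{3-k,k}$.

If the support of $\beta$ is an edge $\omega$, then $k=1$, and there are $40$ such components. Each consists of $\omega$ together with $[\omega,\rho]$ and $\rho$ for the three triangles $\rho\supseteq\omega$. The sheaf $\cA^3=\det\Lambda_\C$ is constant, and its $H^0$ contributes a line to $H^{2,1}$. The sheaf $\cA^2$ has stalks of dimensions $2,1,0$ at $\omega,[\omega,\rho],\rho$. Its cohomology is that of an injection $\C^2\to\C^3$, and its $H^1$ contributes a line to $H^{1,2}$.

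The vectors $5\beta$ with $k=1$ are the permutations of $(1,4,0,0,0)$, $(2,3,0,0,0)$, $(1,1,3,0,0)$ and $(1,2,2,0,0)$. Hence
\[
H^{2,1}(X)=H^1(B,\iota_*\ext^2\Lambda_\C)+\sgn\cdot\big(2\Ind_{\Sym_3}^{\Sym_5}1+2\Ind_{\Sym_2\times\Sym_2}^{\Sym_5}1\big).
\]
Since $h^{2,1}(X)=101$, the first term is a line. This agrees with the representation computed in the introduction of \cite{Sta1}.
\end{example}

\begin{example}[Dependence on the gluing]\label{e:twist}
Let $\cX'=\{x_0x_1x_2x_3=t\sum x_j^4\}\subseteq\P^3_R$, and let $g$ be the involution which changes the signs of $x_0$ and $x_1$. It is symplectic, so its invariants in $H^{1,1}$ of the generic fibre have dimension $12$. Let $\mathcal C_j$ be the regular model of the Tate curve whose special fibre is a cycle of $j$ lines. There is an \'etale double cover $\mathcal C_6\to\mathcal C_3$, with covering involution $g'$. The families
\[
\cX'\times_R\mathcal C_3\qquad\text{and}\qquad(\cX'\times_R\mathcal C_6)/\langle(g,g')\rangle
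\]
are degenerations of the same type, with $B=S^2\times S^1$. Their generic fibres are smooth, with $h^{1,1}=21$ and $h^{1,1}=13$ respectively. So Theorem~\ref{t:general} would be false without the twists. For the second family, $\ell$ has monodromy $-1$ around $S^1$ on those components for which $\beta(g)=-1$, and these components no longer contribute.
\end{example}

\begin{thebibliography}{99}

\bibitem{BB} V. Batyrev and L. Borisov, \emph{Mirror duality and string-theoretic Hodge numbers}, Invent. Math. \textbf{126} (1996), 183--203.

\bibitem{BD} V. Batyrev and D. Dais, \emph{Strong McKay correspondence, string-theoretic Hodge numbers and mirror symmetry}, Topology \textbf{35} (1996), 901--929.

\bibitem{BCS} L. Borisov, L. Chen and G. Smith, \emph{The orbifold Chow ring of toric Deligne--Mumford stacks}, J. Amer. Math. Soc. \textbf{18} (2005), 193--215.

\bibitem{BM} L. Borisov and A. Mavlyutov, \emph{String cohomology of Calabi--Yau hypersurfaces via mirror symmetry}, Adv. Math. \textbf{180} (2003), 355--390.

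\bibitem{CR} W. Chen and Y. Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. \textbf{248} (2004), 1--31.

\bibitem{Dan} V. Danilov, \emph{The geometry of toric varieties}, Russian Math. Surveys \textbf{33} (1978), 97--154.

\bibitem{FFR} S. Felten, M. Filip and H. Ruddat, \emph{Smoothing toroidal crossing spaces}, Forum Math. Pi \textbf{9} (2021), e7.

\bibitem{Gro1} M. Gross, \emph{Toric degenerations and Batyrev--Borisov duality}, Math. Ann. \textbf{333} (2005), 645--688.

\bibitem{Gro2} M. Gross, \emph{The Strominger--Yau--Zaslow conjecture: from torus fibrations to degenerations}, arXiv:0802.3407.

\bibitem{GHS} M. Gross, P. Hacking and B. Siebert, \emph{Theta functions on varieties with effective anti-canonical class}, Mem. Amer. Math. Soc. \textbf{278} (2022).

\bibitem{GS1} M. Gross and B. Siebert, \emph{Mirror symmetry via logarithmic degeneration data I}, J. Differential Geom. \textbf{72} (2006), 169--338.

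\bibitem{GS2} M. Gross and B. Siebert, \emph{Mirror symmetry via logarithmic degeneration data II}, J. Algebraic Geom. \textbf{19} (2010), 679--780.

\bibitem{GS3} M. Gross and B. Siebert, \emph{From real affine geometry to complex geometry}, Ann. of Math. \textbf{174} (2011), 1301--1428.

\bibitem{Ill} L. Illusie, \emph{An overview of the work of K. Fujiwara, K. Kato, and C. Nakayama on logarithmic \'etale cohomology}, Ast\'erisque \textbf{279} (2002), 271--322.

\bibitem{Rua} Y. Ruan, \emph{Discrete torsion and twisted orbifold cohomology}, J. Symplectic Geom. \textbf{2} (2003), 1--24.

\bibitem{Rud} H. Ruddat, \emph{Log Hodge groups on a toric Calabi--Yau degeneration}, Contemp. Math. \textbf{527} (2010), 113--164, arXiv:0906.4809.

\bibitem{Sta1} A. Stapledon, \emph{Representations on the cohomology of hypersurfaces and mirror symmetry}, Adv. Math. \textbf{226} (2011), 5268--5297.

\bibitem{Sta2} A. Stapledon, \emph{New mirror pairs of Calabi--Yau orbifolds}, Adv. Math. \textbf{230} (2012), 1557--1596, arXiv:1011.5006.

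\bibitem{Yas} T. Yasuda, \emph{Twisted jets, motivic measures and orbifold cohomology}, Compos. Math. \textbf{140} (2004), 396--422.

\end{thebibliography}

\end{document}
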